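\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{\it Remark}

\newcommand{\conj}{\overline}
\newcommand{\cz}{{\conj z}}
\newcommand{\cX}{{\conj X}}
\newcommand{\pa}{\partial}
\newcommand{\cpa}{\conj\partial}
\renewcommand{\th}{\theta}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Sym}{\operatorname{Sym}}
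\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The decomposition of global CR invariants]{Logarithmic terms of volume expansions and the decomposition of global CR invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Fefferman's program \cite{F2} calls for a description of the local invariants of strictly pseudoconvex domains and of the numbers obtained by integrating them. The local CR invariants are well understood (\cite{F2}, \cite{BEG}). But the integrands that come from analysis, such as heat coefficients \cite{St} and the logarithmic term of the Szeg\"o kernel (\cite{H1}, \cite{P}), depend on a contact form; only their integrals are invariant. In conformal geometry all integrands of this kind are known. Alexakis \cite{A} proved the conjecture of Deser and Schwimmer \cite{DS} that each is the sum of a local conformal invariant, a divergence and a multiple of the Pfaffian.

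We solve the corresponding problem of CR geometry in all dimensions. If the integral is the same for all contact forms, the integrand is a local CR invariant plus a divergence (Theorem \ref{thmAll}). If it is the same for all pseudo-Einstein contact forms, the only further terms are those giving the total $Q'$-curvature and Marugame's generalizations of it (Theorem \ref{thmPE}). The second result gives the correct form of a conjecture of Hirachi \cite{H3}.

The idea comes from \cite{H1}. There a global invariant is identified with the coefficient of $\log\e$ in an integral over $\{\rho>\e\}$. The identification is made by treating $z$ and $\cz$ as independent variables, discarding everything that is holomorphic across the complexified boundary, and integrating by parts. We run this argument backwards and show that \emph{every} global invariant is such a coefficient. To leading order at the sphere, taking the coefficient of $\log\e$ is a residue map along a hypersurface in $\bP^n\times\bP^n$. Its cokernel lies in a cohomology group of the product, where the two variables separate.

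Let $M$ be a strictly pseudoconvex CR manifold of dimension $2n-1\ge3$ with a contact form $\th$. A \emph{natural form} is a differential form on $M$ whose components in a unitary coframe are universal polynomials in the Tanaka--Webster curvature, torsion and their covariant derivatives, and which does not change when $\th$ is multiplied by a constant. Complex coefficients are allowed. A \emph{divergence} is the differential of a natural $(2n-2)$-form.

For $M\subset\C^n$, a \emph{Fefferman function} is a defining function $r$ solving Fefferman's Monge--Amp\`ere equation modulo $O(r^{n+1})$; it is unique modulo $O(r^{n+2})$ \cite{F1}. Let $R$ be the curvature of the ambient metric on $\C^*\times\C^n$ with potential $|z_0|^2r$, and put $R^{(p,q)}=\conj\nabla{}^{q-2}\nabla^{p-2}R$. A \emph{Weyl invariant of weight $n$} is a linear combination $W$ of complete contractions of tensors $R^{(p_1,q_1)}\otimes\dots\otimes R^{(p_k,q_k)}$ with $\sum(p_i-1)=n$. By \cite{F2}, its boundary value is a local CR invariant, so $W\th\wedge(d\th)^{n-1}$ is a natural form independent of $\th$.

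\begin{mainthm}\label{thmAll}
Let $I$ be a natural $(2n-1)$-form. Suppose that $\int_{\pa\Omega}I$ is independent of $\th$ for every smoothly bounded strictly convex domain $\Omega\subset\C^n$. Then there are a Weyl invariant $W$ of weight $n$ and a natural form $\eta$ such that
$$
 I=W\,\th\wedge(d\th)^{n-1}+d\eta
$$
for every $(M,\th)$.
\end{mainthm}

Thus the Pfaffian has no CR counterpart. To our knowledge this was known only for $n=2$, where the natural forms are easily listed. The closest result in higher dimensions is the K\"ahler analogue, due to Alexakis and Hirachi \cite{AH}.

More invariants appear if the contact forms are restricted. Write $\th[r]=\frac i2(\pa r-\cpa r)|_M$. A contact form is \emph{pseudo-Einstein} if it is locally volume-normalized by a closed $(n,0)$-form \cite{L}. Equivalently, to infinite order at each point, $\th=\th[r]$ for a Fefferman function $r$ in suitable coordinates. Take such an $r$ and an invariant polynomial $\Phi$ of degree $k\le n-1$ on $\mathfrak{gl}(n+1,\C)$. The characteristic form $\Phi(R)$ descends to a closed $(k,k)$-form near $M$, and we set
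\begin{equation}\label{Xi}
 \Xi_\Phi=\pa\log r\wedge\cpa\log r\wedge(\pa\cpa\log r)^{n-k-1}\wedge\Phi(R).
\end{equation}
The coefficient of $\log\e$ in $\int_{r>\e}\Xi_\Phi$ is, up to sign, the integral over $M$ of a natural form $I_\Phi$, given in \eqref{res} below. These integrals are the invariants of Marugame \cite{M}, written here with the ambient curvature. For $\Phi=1$ one gets a multiple of the total $Q'$-curvature (\cite{CY}, \cite{H2}).

\begin{mainthm}\label{thmPE}
Let $I$ be a natural $(2n-1)$-form. Suppose that $\int_{\pa\Omega}I$ is independent of the pseudo-Einstein contact form for every smoothly bounded strictly convex domain $\Omega\subset\C^n$. Then there are invariant polynomials $\Phi_k$ of degree $k$, a Weyl invariant $W$ of weight $n$ and a natural form $\eta$ such that
$$
 I=\sum_{k=0}^{n-1}I_{\Phi_k}+W\,\th\wedge(d\th)^{n-1}+d\eta
$$
for every pseudo-Einstein $(M,\th)$.
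\end{mainthm}

Hirachi \cite{H3} conjectured such a decomposition with $Q'$ as the only additional term, which is correct for $n=2$. Case and Gover \cite{CG} then found a second invariant for $n=3$. It was extended to all dimensions in \cite{M} and \cite{CT}, and it led to counterexamples to the conjecture in its strong form (\cite{RS}, \cite{CT}). See also \cite{Ma} on secondary characteristic classes. Theorem \ref{thmPE} says that Marugame's list is complete.

The proof also identifies the divergences among these integrands, in analogy with Gilkey's theorem \cite{G} in Riemannian geometry.

\begin{mainprop}\label{propDiv}
Let $I$ be as in Theorem $\ref{thmAll}$. If $\int_{\pa\Omega_t}I$ is constant for every smooth family of strictly convex domains $\Omega_t$, then $I$ is a divergence.
\end{mainprop}

By \cite[Theorem 1]{H1}, this applies to the logarithmic term of the Szeg\"o kernel. We recover in this way Boutet de Monvel's theorem \cite{BdM} that its integral vanishes.

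Our argument depends on a formal embedding of $M$ in $\C^n$, and so leaves the following open.

\medskip
\noindent{\bf Question.} {\em Does the decomposition into a local invariant and a divergence hold for partially integrable almost CR structures?}
\medskip

In \S\ref{sec-modules} we express the leading term of a natural form as a section of a $\calD$-module on the complexified sphere. In \S\ref{sec-residue} we compute the cohomology of this module and prove that the residue map is surjective. The two theorems are proved in \S\ref{sec-proofs} and the proposition in \S\ref{sec-div}. Three further devices are borrowed. The induction on leading terms follows \cite{F2} and \cite{BEG}. The passage from an integrand to a cocycle is the descent method, used for Weyl anomalies by Boulanger \cite{Bou}. Raising weights with the ambient Laplacian appears in the conformal setting in \cite{CKLTY}.

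\section{Natural forms as sections of $\calD$-modules}\label{sec-modules}

We treat two cases in parallel. In Case I all contact forms are allowed, and in Case II only pseudo-Einstein ones.

\subsection{Normal coordinates}\label{normal}
Put $\rho_0=z_n+\cz_n-|z'|^2$, and give $z'$ weighted degree $1$ and $z_n$ weighted degree $2$. By \cite{CM}, at each point of $M$ there are formal coordinates in which $M=\{\rho_0+A=0\}$, with $A(z',\cz',\Im z_n)$ in normal form. Every formal series on $\{\rho_0=0\}$ is uniquely the sum of a series in normal form and one of the form $\Re(v\rho_0)$, with $v$ a holomorphic vector field.

Let $r_A$ be the Fefferman function in these coordinates and write $\th=e^\Upsilon\th[r_A]$. The normal coordinates are parametrized by the isotropy group of the sphere. We choose them so that $\Upsilon$ and $d\Upsilon$ vanish at $0$, which fixes them up to $U(n-1)$. In Case II we have $\Upsilon=h+\conj h$ with $h$ holomorphic and $h(0)=0$.

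The Tanaka--Webster tensors at $0$ are polynomials in the Taylor coefficients of $(A,\Upsilon)$. Conversely, those coefficients are polynomials in the Tanaka--Webster tensors: this holds for the jets of the structure in the coordinates of \cite{JL}, and formal embedding and normalization are polynomial operations. Hence natural forms are the polynomials in $(A,\Upsilon)$, with values in forms at $0$, that are equivariant under $U(n-1)$ and dilations. In Case II we may use $(A,h)$ instead, since $dh$ is a differential expression in $\Upsilon$.

Under dilations, a coefficient of $A$ of weighted degree $m$ has weight $m-2\ge2$. The coefficients of $\Upsilon$ and $h$ have positive weight, and the components of a form have weight at most $2n$. We say that a natural form has \emph{order} $\ge k$ if all its terms have degree $\ge k$ in $A$. Thus
\begin{equation}\label{finite}
 \text{a natural form of order $\ge n+1$ is zero.}
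\end{equation}
Order $\ge k$ is equivalent to being $O(t^k)$ along every family $(M_t,\th_t)$ with $M_0$ spherical; for one direction consider the family $tA$.

To define $I_\Phi$, let $\xi$ be the $(1,0)$ vector field with $\xi r=1$ and $\xi\lrcorner\,\pa\cpa r\equiv0$ mod $\cpa r$, and put $\nu=\Re\xi$. For a smooth form $\Psi$ of top degree,
\begin{equation}\label{parts}
 m\,r^{-m-1}\Psi=r^{-m}L_\nu\Psi-d(r^{-m}\nu\lrcorner\,\Psi).
\end{equation}
With $j=n-k$, the form $r^{j+1}\Xi_\Phi$ is smooth. So $\Xi_\Phi$ equals $r^{-1}dr\wedge I_\Phi$ modulo smooth forms and differentials of forms with poles, where
\begin{equation}\label{res}
 I_\Phi=\frac1{j!}\,\nu\lrcorner\,L_\nu^j(r^{j+1}\Xi_\Phi)\big|_M.
\end{equation}
By homogeneity, $I_\Phi$ involves only coefficients of $r=e^{h+\conj h}r_A$ of weighted degree $\le2n+2$. These are unambiguous, so $I_\Phi$ is natural.

Suppose that $M=\pa\Omega$ and that $r$ is replaced by $e^{h+\conj h}r$, with $h$ holomorphic near $\conj\Omega$. Then $\Xi_\Phi$ changes by the differential of
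$$
 \big((h-\conj h)\,d\log r+h\,d\conj h\big)\wedge(\pa\cpa\log r)^{j-1}\wedge\Phi(R),
$$
which contains no logarithm. Hence $\int_MI_\Phi$ is unchanged. We shall use the hypothesis of Theorem \ref{thmPE} only for such changes of $\th$.

\subsection{De Rham cohomology of $\calD$-modules}\label{review}
Let $V=\C^{n+1}$, $G=SL(V)$, $X=\bP(V)$, $\cX=\bP(V^*)$ and $Z=X\times\cX$. The pairing $\rho=\langle\zeta,\conj\zeta\rangle$ of $\zeta\in V$ and $\conj\zeta\in V^*$ is a section of $\calO(1,1)$, and we put $Y=\{\rho=0\}$. A hermitian form of signature $(1,n)$ embeds $X$ in $Z$ as a totally real submanifold, which meets $Y$ in the sphere $S$. In suitable affine coordinates $\rho$ is $1-|z|^2$ or $\rho_0$. The hyperplane classes $x$ and $y$ of $X$ and $\cX$ generate $H^*(Z)$ and $H^*(Y)$.

By a \emph{module} we mean an algebraic quasi-coherent left $\calD$-module that is $\calO$-flat and carries a compatible action of $G$. Tensor products are over $\calO$, and pull-backs are not indicated. We write $h^d(U,\calG)$ for the $G$-invariant part of the hypercohomology of the de Rham complex $\Omega_U^\bullet\otimes\calG$, which starts in degree $0$. Taking invariants is exact.

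We use the following standard facts (see \cite{HTT}). The K\"unneth formula and the Leray spectral sequence hold. In particular, affine bundles do not change cohomology, and a $\C^*$-bundle $U\to U'$ with Chern class $c$ has a Gysin sequence
\begin{equation}\label{gysin}
 h^d(U',\calG)\to h^d(U,\calG)\to h^{d-1}(U',\calG)\xrightarrow{\ c\ }h^{d+1}(U',\calG).
\end{equation}
If $\calL$ is a line bundle and $m=\dim U$, integration by parts gives a quasi-isomorphism
\begin{equation}\label{induced}
 \Omega^\bullet_U\otimes\Diff(\calL,\calO)\otimes\calG\ \simeq\ \Omega_U^m\otimes\calL^{-1}\otimes\calG\,[-m].
\end{equation}
Finally, let $\calG$ be a module on $Z$. The map $\alpha\mapsto\rho^{-1}d\rho\wedge\alpha$ is a quasi-isomorphism from $\Omega_Y^{\bullet-1}\otimes\calG$ to the complex of forms with poles on $Y$ modulo regular forms; poles of higher order are removed as in \eqref{parts}. This gives the residue sequence
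\begin{equation}\label{resseq}
 h^{d+1}(Z\setminus Y,\calG)\xrightarrow{\Res}h^d(Y,\calG)\xrightarrow{\ i_*\ }h^{d+2}(Z,\calG).
\end{equation}

Sections of our modules will be differential expressions in several arguments. To \emph{evaluate on $S$}, we take the arguments living on $X$ (resp.\ $\cX$) to be holomorphic (resp.\ antiholomorphic) near the closed ball, and those living on $Y$ to be smooth on $S$.

Call a module on $Y$ \emph{free} if it is a direct summand of $\calF\otimes\calG$, where $\calF=\Diff_Y(\calL,\calO)$ or $\calF=\Diff_Z(\calL,\calO)|_Y$. In the first case the expressions are linear in an unrestricted argument on $Y$. In the second they are bilinear in unrestricted arguments $g(z)$ and $g'(\cz)$. The next lemma is an elementary counterpart of the uniqueness of the operator $R(z,D_z)$ in \cite[\S2.4]{H1}.

\begin{lem}\label{free}
A free module has $h^d(Y,\cdot)=0$ for $d<2n-1$. An invariant $(2n-1)$-form with values in a free module represents zero if all its evaluations on $S$ have integral zero.
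\end{lem}

{\em Proof.}
Locally $\calD_Z|_Y=\bigoplus_m\calD_Y\nu^m$ for a transversal vector field $\nu$. So by \eqref{induced} the de Rham complex has a single cohomology sheaf, in degree $2n-1$, and $h^{2n-1}$ consists of its invariant sections.

Near $S$ take $\nu=\sum z_j\pa/\pa z_j$. Integration by parts brings the given form to $\sum_m a_m\nu^m(gg')$, where the $a_m$ depend only on the other arguments. Since the products $gg'$ span a dense subspace of $C^\infty(\C^n)$, the hypothesis forces $a_m=0$ on $S$. Evaluations realize a Zariski dense set of finite jets, so the $a_m$ vanish identically. The section is then zero on an open set, and everywhere by invariance. The case of an argument on $Y$ is the same, with only $m=0$.
\qed

\subsection{Leading terms}\label{leading}
On $X$ let $\calV=\Diff(\calO(1),\calO)$. Applying an operator to linear forms gives an exact sequence of modules
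\begin{equation}\label{A}
 0\to\calA\to\calV\to V\otimes\calO\to0.
\end{equation}
Define $\conj\calV$ and $\conj\calA$ on $\cX$ in the same way, and put
$$
 \calK_k=\calA^{\otimes k}\boxtimes\conj\calA{}^{\otimes k}.
$$
A section of $\calK_k$ is a $k$-linear differential expression in sections $f_1,\dots,f_k$ of $\calO(1,1)$ which, in affine coordinates, involves only the $\pa^\alpha\cpa{}^\beta f_i$ with $|\alpha|,|\beta|\ge2$.

Contact forms on $S$ are $\th[\rho/\sigma]$, where $\sigma$ is a positive section of $\calO(1,1)$. In Case I, let $J\to Y$ be the space of infinite jets of nonvanishing sections $\sigma$ of $\calO(1,1)|_Y$. In Case II we have $\sigma=s\conj s$. We then let $J_X$ and $J_\cX$ be the jet spaces of nonvanishing sections $s$ and $\conj s$ of $\calO(1)$, and let $J$ be the part of $J_X\times J_\cX$ over $Y$. The direct images $\calB$, $\calB_X$, $\calB_\cX$ of the structure sheaves are modules under total differentiation. From now on, invariance includes invariance under multiplying $\sigma$, or each of $s$ and $\conj s$, by constants.

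The group $G$ acts transitively on the $1$-jets of $\sigma$, and on those of $s$, with reductive stabilizers. Higher jets form affine bundles over these. Hence $J$ and $J_X$ are affine, and $h^*(Y,\calK_k\otimes\calB)$ is computed by global invariant forms.

The de Rham complex of $J$ is the variational bicomplex \cite{An}. Its row of vertical degree $q$ is the de Rham complex on $Y$ of $\calB\otimes\Lambda^q\calD$. Here $\calD=\calD_Y$ in Case I and $\calD=\calD_X\oplus\calD_\cX$ in Case II, acting on the variations of $\log\sigma$, or of $\log s$ and $\log\conj s$. Projection to the row $q=0$ gives the \emph{horizontal part}
$$
 h^d(J,\calK_k)\to h^d(Y,\calK_k\otimes\calB).
$$

Consider a family $M_t=\{\rho+tf+O(t^2)=0\}$ with allowed contact forms $\th_t$. Let $r_t=\rho+t\dot r+O(t^2)$ be Fefferman functions for $M_t$. Note that $\dot r$ is a possible choice of $f$.

\begin{lem}\label{dictionary}
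{\rm (i)} For a natural $p$-form $I$ of order $\ge k$, there is an invariant section $I_k$ of $\Omega_Y^p\otimes\calK_k\otimes\calB$, symmetric in the $f_i$, such that
$$
 I(M_t,\th_t)=t^kI_k(f,\dots,f;\th_0)+O(t^{k+1}).
$$

{\rm (ii)} For each invariant section $\eta$ of $\Omega_Y^p\otimes\calK_k\otimes\calB$, there is a natural form equal to $t^k\eta(\dot r,\dots,\dot r;\th_0)+O(t^{k+1})$ along every such family.
\end{lem}

{\em Proof.}
After an automorphism of $S$, we may work at the origin of coordinates that are normal for $(S,\th_0)$. The normalizing maps of $(M_t,\th_t)$ are then $F_t=\mathrm{id}+tv+O(t^2)$.

(i) We have $A=t\dot A+O(t^2)$, where $\dot A$ is the normal form component of $f|_S$. Let $g$ be holomorphic and $\ell$ affine. On $\{\rho_0=0\}$, the function $g\conj\ell$ is a derivative of $\rho_0$ along a holomorphic vector field. So the linear map $f\mapsto\dot A$ kills $g\conj\ell$ and its conjugate, which means that the coefficients of $\dot A$ lie in the fiber of $\calK_1$.

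Substitute $\dot A$ into the part of $I$ of degree $k$ and polarize. The result is a $GL(n-1)$-equivariant polynomial on the normalized jets of $\th_0$. It extends to an invariant section because $G$ is transitive on the $1$-jets of $\sigma$.

(ii) Define the natural form by evaluating $\eta$ at $0$ on $f_i=r_A-\rho_0$ and on $\Upsilon$ (resp.\ $h$). All Taylor coefficients that occur have positive weight. So only those of $r_A$ of weighted degree $\le2n+2$ are needed, and these are well-defined polynomials in $A$. The transformation law
$$
 r_A\circ F_t=|\det F_t'|^{2/(n+1)}r_t\mod O(r_t^{n+2})
$$
shows that, in these degrees, $\dot r_A-\dot r$ is a sum of terms $g\conj\ell$ and their conjugates. They are killed by $\calK_1$.
\qed

\section{Residues along the complexified boundary}\label{sec-residue}

Fix $k\ge0$ and write $\calK=\calK_k$. By \eqref{A}, the module $\calA$ is resolved by the complex $\calC=[\calV\to V\otimes\calO]$ in degrees $0$ and $1$. So $\calK$ is resolved by $\calC^{\otimes k}\boxtimes\conj\calC{}^{\otimes k}$, whose last term is the constant module $V^{\otimes k}\otimes V^{*\otimes k}\otimes\calO$ in degree $2k$. Let $E=(V^{\otimes k}\otimes V^{*\otimes k})^G$ be the space of invariant $k$-linear forms on $\mathfrak{gl}(V)$. Inclusion of the last term gives maps
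$$
 \iota\colon H^{d-2k}(U)\otimes E\to h^d(U,\calK),\qquad U=Y,\ Z,
$$
which commute with $i_*$ and with multiplication by $x$ and $y$.

A vector $v\in V$ lifts to the section $g\mapsto\pa_vg$ of $\calV$, whose differential is an $\calA$-valued $1$-form. Taking products of such forms, we see that for $\phi\in E$ the class $\iota(1\otimes\phi)$ is represented, up to sign, by the closed $(k,k)$-form
\begin{equation}\label{Theta}
 \phi(\Theta)=\phi(\Theta_1,\dots,\Theta_k),\qquad
 \Theta_i=\pa\cpa\big(\pa^2f_i/\pa\zeta\,\pa\conj\zeta\big).
\end{equation}

\subsection{Cohomology on one factor}
Let $T$ be the tangent space of $X$ at a point. We repeatedly use the first fundamental theorem for $GL(T)$: invariant tensors are obtained by pairing each copy of $T$ with a copy of $T^*$.

\begin{lem}\label{factor}
Let $k\ge1$.

{\rm (i)} If $\calG$ is a term of $\calC^{\otimes k}$ other than the last, then $h^d(X,\calG\otimes V^{*\otimes k})=0$ for $d\le2n-k$. Consequently the map
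$$
 H^{d-k}(X)\otimes E\to h^d(X,\calA^{\otimes k}\otimes V^{*\otimes k})
$$
is bijective for $d\le2n-k$.

{\rm (ii)} For $d>n$, the de Rham cohomology of $\calA^{\otimes k}$ in degree $d$ vanishes unless $d\equiv k\bmod2$ and $d\le2n-k$. All its irreducible constituents occur in $V^{\otimes k}$.
\end{lem}

{\em Proof.}
(i) Each summand of $\calG$ has a factor $\calV$, which we remove by \eqref{induced}. Then $h^{n+q}$ is the invariant part of the $q$th cohomology of a union of homogeneous vector bundles. It is computed by $SU(n+1)$-invariant Dolbeault forms.

Up to powers of $\calO(1)$, which cancel, the fibers of $\calV$, $V$ and $V^*$ are $\Sym T$, $\C\oplus T$ and $\C\oplus T^*$. Also $\Lambda^nT^*\otimes\Lambda^q\conj T{}^*=\Lambda^{n-q}T^*$. So a cochain is an invariant in the product of $\Lambda^{n-q}T^*$, of $k-1$ symmetric powers of $T$, and of some copies of $T^*$. The $n-q$ skew indices must be paired with distinct symmetric powers. Hence there are no nonzero cochains if $n-q\ge k$.

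(ii) It suffices to show that, for $q\ge1$, the group $H^q(X,\Omega^a\otimes\calA^{\otimes k})$ vanishes unless $q=a-k$, and has only constituents of $V^{\otimes k}$.

Let $Q=TX\otimes\calO(-1)$. The filtration of $\calA$ by the order of operators has quotients $\Sym^jQ\otimes\calO(j-1)$, $j\ge2$. Take such quotients with indices $j_1,\dots,j_k$, and put $e=\sum(j_i-2)\ge0$. Their product with $\Omega^a$ is a sum of bundles
$$
 \mathbb S_\lambda Q\otimes\calO(-m),\qquad m=a-k-e,\quad|\lambda|+m=k.
$$
By Pieri's rule, $\lambda$ arises from $(0^{n-a},(-1)^a)$ by adding $k$ horizontal strips.

Bott's theorem \cite{Bo} says the following. There is no cohomology if $m$ is one of the numbers $\lambda_i+n+1-i$. Otherwise the cohomology lies in the degree $q$ that counts those smaller than $m$. As these numbers are nonnegative, $q\ge1$ requires $m\ge1$, and hence $a>k$. The last $a-k$ entries of $\lambda$ are then still $-1$, and they give the numbers $a-k-1,\dots,1,0$. Therefore $m=a-k$ and $q=a-k$. The highest weight of the cohomology is $(\lambda_1,\dots,\lambda_{n-q},0,\dots,0)$, a partition of $k$.
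\qed

\subsection{Cohomology on $Y$}
By a \emph{contraction of weight $w$} we mean a linear combination $C$ of complete contractions of tensors
$$
 \pa_\zeta^{p_1}\pa_{\conj\zeta}^{q_1}f_1\otimes\dots\otimes\pa_\zeta^{p_k}\pa_{\conj\zeta}^{q_k}f_k,
 \qquad p_i,q_i\ge2,\quad\sum(p_i-1)=w.
$$
It is a section of $\calK$ homogeneous of bidegree $(-w,-w)$. Since $\Omega_Y^{2n-1}=\calO(-n,-n)|_Y$, a contraction of weight $n$ restricts to an invariant $\calK$-valued top form on $Y$.

\begin{prop}\label{key}
{\rm (i)} On $Y$, the map $\iota$ is surjective for $d\le2n-2$.

{\rm (ii)} Multiplication by $c$ is injective on $h^{2n-2}(Y,\calK)$, for $c=x+y$ and for $c=y$.

{\rm (iii)} Every class in $h^{2n-1}(Y,\calK)$ is a residue, and is represented by a contraction of weight $n$. For $k=0$ this group is zero.
\end{prop}

{\em Proof.}
(i) Apart from the last one, the summands in the resolution of $\calK$ are of two kinds. Those containing both $\calV$ and $\conj\calV$ are free on $Y$, and Lemma \ref{free} applies to them.

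The others, which we call \emph{one-sided}, lie in degrees $m\ge k$ and are pulled back from one factor, say $X$. Since $Y\to X$ is a $\bP^{n-1}$-bundle, their $h^{d-m}$ on $Y$ is built from the groups $h^{d-m-2i}$ on $X$, $i\ge0$. By Lemma \ref{factor} (i), these vanish whenever $d\le2n$. Thus for $d\le2n-2$ only the last term contributes.

(ii) Put $j=n-k$. By (i) we may assume $j\ge1$ and write a class as $u=\iota(\varphi)$, where $\varphi(x,y)$ is a homogeneous polynomial of degree $j-1$ with coefficients in $E$. If $cu=0$, then
$$
 0=i_*(cu)=\iota\big((x+y)\,c\,\varphi\big)\quad\text{in }h^{2n+2}(Z,\calK).
$$
By Lemma \ref{factor} (i), the space $x^a\otimes V^{\otimes k}$ injects into the de Rham cohomology of $\calA^{\otimes k}$ for $a\le j$. The K\"unneth formula then shows that $\iota$ is injective on the sum of the spaces $x^ay^b\otimes E$ with $a,b\le j$. Hence, as polynomials,
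$$
 (x+y)\,c\,\varphi=x^{j+1}\phi'+y^{j+1}\phi'',\qquad\phi',\phi''\in E.
$$
No nonzero binomial of this form is divisible by $(x+y)^2$ or by $(x+y)y$. So $\varphi=0$.

(iii) For $k=0$, recall that $Y$ has no odd cohomology. Let $k\ge1$. We first show that $h^{2n+1}(Z,\calK)=0$. Consider a K\"unneth component of degrees $d_1+d_2=2n+1$, with $d_2>n$, say. If it is nonzero, Lemma \ref{factor} (ii) gives $d_2\equiv k\bmod2$ and $d_2\le2n-k$, and the second factor consists of constituents of $V^{*\otimes k}$. Therefore $h^{d_1}(X,\calA^{\otimes k}\otimes V^{*\otimes k})\ne0$. But $d_1<d_2\le2n-k$ and $d_1-k$ is odd, which contradicts Lemma \ref{factor} (i).

By \eqref{resseq}, every class is thus a residue. As $Z\setminus Y=G/GL(n)$ is affine, it is the residue of $u\mu$. Here $\mu$ is the invariant volume form, which has a pole of order $n+1$, and $u$ is an invariant section of $\calK$ on $Z\setminus Y$.

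At the center of the ball, $u$ is a combination of complete contractions of affine derivatives of the $f_i$. By Euler's identity, a contraction in $(\zeta,\conj\zeta)$ agrees there, up to sign, with the same contraction in affine coordinates plus terms with fewer derivatives. By induction on the number of derivatives, $u$ is a sum of terms $\rho^wC$, where $C$ has weight $w\ge k\ge1$.

If $w>n$, the form $\rho^wC\mu$ is regular and has no residue. If $w=n$, it has a simple pole, and its residue is a constant multiple of $C|_Y$. Suppose that $w<n$, and let $\Delta=\sum\pa^2/\pa\zeta_i\pa\conj\zeta_i$. Then
$$
 \rho\Delta(\rho^wC)=w(n-w)\rho^wC+\rho^{w+1}\Delta C .
$$
On functions of bidegree $(0,0)$, the operator $\rho\Delta$ is the invariant Laplacian of the ball. So the left side times $\mu$ is exact. Since $w(n-w)\ne0$ and $\Delta C$ is a contraction of weight $w+1$, we can raise the weight until it equals $n$.
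\qed

\section{Proofs of the main theorems}\label{sec-proofs}

Both proofs proceed by induction on the order. Let $I$ satisfy the hypothesis and have order $\ge k$. We shall subtract forms of the asserted types so that the remainder has order $\ge k+1$. The remainder again satisfies the hypothesis, and \eqref{finite} ends the induction.

Apply the hypothesis to the convex hypersurfaces $M_t=\{1-|z|^2+tf=0\}$, with $f$ smooth and real; in Case II take $\th_t=\th[r_t/|s|^2]$. Taking the coefficient of $t^k$ and polarizing, we find that
\begin{equation}\label{hyp}
 \int_SI_k(f_1,\dots,f_k;\th_0)\quad\text{is independent of }\th_0 .
\end{equation}

In each case we first show that the class of $I_k$ is the horizontal part of a class $\gamma\in h^{2n-1}(J,\calK)$. By the filtration by vertical degree, the successive obstructions to this lie in
\begin{equation}\label{obstr}
 h^{2n-q}(Y,\calK\otimes\calB\otimes\Lambda^q\calD),\qquad q\ge1.
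\end{equation}
The first of them is the class of the variation $\delta I_k$ with respect to $\th_0$.

\subsection{Proof of Theorem \ref{thmAll}}\label{proof1}
Here the modules in \eqref{obstr} are free. By Lemma \ref{free} and \eqref{hyp}, the class of $\delta I_k$ is zero, and so are the groups with $q\ge2$. Hence $\gamma$ exists.

Up to affine bundles, $J$ is the $\C^*$-bundle over $Y$ with Chern class $x+y$. So $\gamma$ comes from $h^{2n-1}(Y,\calK)$, by \eqref{gysin} and Proposition \ref{key} (ii). We apply Proposition \ref{key} (iii) and take horizontal parts. Since $J$ is affine, this gives
\begin{equation}\label{flat1}
 I_k=C+d\eta_k,
\end{equation}
where $C$ is a contraction of weight $n$ and $\eta_k$ is an invariant section of $\Omega_Y^{2n-2}\otimes\calK\otimes\calB$.

Now put $f_i=\dot r$ in \eqref{flat1}. The ambient metric of $r_t$ is flat at $t=0$, and its tensor $R^{(p,q)}$ is $\pm t\,\pa_\zeta^p\pa_{\conj\zeta}^q\dot r+O(t^2)$. So $C(\dot r,\dots,\dot r)$ is the leading term of $W_k\th\wedge(d\th)^{n-1}$ for a Weyl invariant $W_k$ of weight $n$. Let $\widetilde\eta_k$ be the natural form that Lemma \ref{dictionary} (ii) attaches to $\eta_k$. Then
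$$
 I-W_k\,\th\wedge(d\th)^{n-1}-d\widetilde\eta_k
$$
is $O(t^{k+1})$ along every family, and so has order $\ge k+1$.
\qed

\subsection{Proof of Theorem \ref{thmPE}}
The variations of $s$ are holomorphic, so the modules in \eqref{obstr} need no longer be free.

\begin{lem}\label{descent}
In Case {\rm II}, the groups \eqref{obstr} vanish for $q\ge2$, and the class of $\delta I_k$ is zero.
\end{lem}

{\em Proof.}
The summands of $\Lambda^q\calD$ that involve both $\calD_X$ and $\calD_\cX$ give free modules and have $q\ge2$, so Lemma \ref{free} disposes of them. By symmetry it remains to treat $\Lambda^q\calD_X$. Put $\calG=\calA^{\otimes k}\otimes\calB_X\otimes\Lambda^q\calD_X$ and let
$$
 u\in h^{2n-q}\big(Y,\calG\boxtimes(\conj\calA{}^{\otimes k}\otimes\calB_\cX)\big)
$$
be arbitrary if $q\ge2$, and the class of $\delta_sI_k$ if $q=1$. We show that $u=0$.

Resolve $\conj\calA{}^{\otimes k}$ by $\conj\calC{}^{\otimes k}$. All terms but the last give free modules, and the only one of these that can contribute is the term of degree $0$ when $q=1$. The image of $u$ there is zero by \eqref{hyp} and Lemma \ref{free}. Thus $u$ comes from
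$$
 h^d(Y,\calG'\boxtimes\calB_\cX),\qquad\calG'=\calG\otimes V^{*\otimes k},\quad d=2n-q-k.
$$

Next we lift this class to $h^d(Y',\calG')$, where $Y'=Y\times_\cX J_\cX$. The obstructions lie in the groups $h^{d+1-i}$ of the free modules $\calG'\boxtimes(\calB_\cX\otimes\Lambda^i\calD_\cX)$, $i\ge1$. These groups vanish unless $k=0$ and $q=i=1$. In that case the obstruction is the class of $\delta_{\conj s}\delta_sI_0$, which is again zero by \eqref{hyp} and Lemma \ref{free}.

It now suffices to prove that $h^d(Y',\calG')=0$. Since $J_X$ is affine, \eqref{induced} shows that $\calG'$ has cohomology on $X$ only in degree $n$. The fibers of $Y'\to X$ have the cohomology of $\C^n\setminus\{0\}$, and $d\le2n-1$. Hence $h^d(Y',\calG')=h^d(X,\calG')$, and we may assume $d=n$, that is, $q=n-k$.

After integration by parts in one variation, a class is given by a $GL(T)$-invariant tensor. Its copies of $T$ are grouped in symmetric blocks:
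\begin{itemize}
\item $k$ blocks of size $\ge2$, from $\calA^{\otimes k}$;
\item some blocks of size $\ge2$, from the higher jets of $s$;
\item $q-1$ blocks from the remaining variations.
\end{itemize}
Its copies of $T^*$ are the $n$ in $\Lambda^nT^*$ and at most $k$ from $V^{*\otimes k}$. No block can be paired with $\Lambda^nT^*$ twice. So each block of the first two kinds uses one of the other $k$ copies of $T^*$, and there are no blocks of the second kind. This leaves $k+q-1=n-1$ blocks for $n$ skew indices. The tensor is therefore zero.
\qed

\medskip

Thus $\gamma$ exists. Let $U$ be the quotient of $J$ by the constant rescalings of $s$. Up to affine bundles, $U$ is the $\C^*$-bundle over $Y$ with Chern class $y$. By \eqref{gysin} and Proposition \ref{key} (ii), all of $h^{2n-1}(U,\calK)$ comes from $Y$. The Gysin sequence of $J\to U$ therefore gives an exact sequence
\begin{equation}\label{fiber}
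 h^{2n-1}(Y,\calK)\to h^{2n-1}(J,\calK)\xrightarrow{\ \pi_*\ }h^{2n-2}(U,\calK),
\end{equation}
where $\pi_*$ is contraction with the generator of the $\C^*$-action.

Put $j=n-k$. Proposition \ref{key} (i) gives $h^{2n-3}(Y,\calK)=0$, so the last group in \eqref{fiber} also comes from $Y$. Since $y=0$ on $U$, this group is zero for $j\le0$. For $j\ge1$ it consists of the classes $x^{j-1}\phi(\Theta)$ with $\phi\in E$.

\begin{lem}\label{cocycle}
Let $j\ge1$ and $\phi\in E$. There is a class $\gamma_\phi\in h^{2n-1}(J,\calK)$ with $\pi_*\gamma_\phi=\pm x^{j-1}\phi(\Theta)$ whose horizontal part is, up to sign, the residue of
\begin{equation}\label{Xilin}
 \pa\log r\wedge\cpa\log r\wedge(\pa\cpa\log r)^{j-1}\wedge\phi(\Theta),\qquad r=\rho/s\conj s .
\end{equation}
\end{lem}

{\em Proof.}
We compute $h^*(J,\calK)$ by forms on $J_X\times J_\cX$ with poles on $J$, modulo regular forms. The $1$-jets of $s$ and $\conj s$ are linear forms $\ell$ and $\conj\ell$, and we normalize $\zeta$ and $\conj\zeta$ by $\ell(\zeta)=\conj\ell(\conj\zeta)=1$. Then $\rho$ becomes the function $r$.

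The connection forms $a=\ell(d\zeta)$ and $b=\conj\ell(d\conj\zeta)$ have horizontal part zero. Their differentials represent the hyperplane classes up to a common sign, and we write $x=da$, $y=db$. Put
$$
 \alpha=\rho^{-1}\langle d\zeta,\conj\zeta\rangle-a,\qquad
 \beta=\rho^{-1}\langle\zeta,d\conj\zeta\rangle-b,\qquad
 \omega=-\pa\cpa\log\rho.
$$
These forms are basic for the rescalings of $s$ and $\conj s$. They satisfy $d\alpha=\omega-x$ and $d\beta=-\omega-y$.

Let $P_m$ denote the complete symmetric polynomial of degree $m$, and put $P=P_{j-1}(x,-y,\omega)$. Then
$$
 (\omega-x)P=P_j(\omega,-y)-P_j(x,-y),\qquad
 (\omega+y)P=P_j(\omega,x)-P_j(x,-y),
$$
and therefore
$$
 d(\alpha\wedge\beta\wedge P)=\alpha\wedge P_j(\omega,x)+\beta\wedge P_j(\omega,-y)-(\alpha+\beta)\wedge P_j(x,-y).
$$

Now $\alpha$, $\omega$ and $x$ lie in the ideal generated by $\Omega^1_X$, and $\phi(\Theta)$ lies in its $k$th power. Since $1+j+k>n$, the first term on the right is killed by $\phi(\Theta)$. So is the second, by symmetry. Moreover, $\alpha+\beta\equiv\rho^{-1}d\rho$ modulo regular forms, and $P_j(x,-y)=d\tau$ for
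$$
 \tau=a\wedge P_{j-1}(x,-y)-b\wedge(-y)^{j-1}.
$$
Hence
$$
 \gamma_\phi=\big(\alpha\wedge\beta\wedge P-\rho^{-1}d\rho\wedge\tau\big)\wedge\phi(\Theta)
$$
is closed modulo regular forms.

Its contraction with the generator is $\pm\rho^{-1}d\rho\wedge P_{j-1}(x,-y)\wedge\phi(\Theta)$ modulo regular forms, which represents $\pm x^{j-1}\phi(\Theta)$ on $U$. Its horizontal part is obtained by setting $a$, $b$, $x$, $y$ equal to zero, and this gives \eqref{Xilin} up to sign.
\qed

\medskip

By \eqref{fiber} and Lemma \ref{cocycle}, we have $\gamma=\gamma_\phi+\gamma'$, where $\gamma'$ comes from $Y$ and the first term is absent if $k\ge n$. The residue of \eqref{Xilin} is represented by the form $I_\phi$ obtained from it by formula \eqref{res}. Changing the sign of $\phi$ if necessary and using Proposition \ref{key} (iii), we obtain
$$
 I_k=I_\phi+C+d\eta_k
$$
in place of \eqref{flat1}.

The curvature form of the ambient metric of $r_t$ is $\pm t\,\Theta+O(t^2)$, where $\Theta$ is given by \eqref{Theta} with $f_i=\dot r$. So $I_\phi(\dot r,\dots,\dot r)$ is the leading term of $I_{\Phi_k}$, for $\Phi_k(\Theta)=\pm\phi(\Theta,\dots,\Theta)$. The terms $C$ and $\eta_k$ are treated as in \S\ref{proof1}. Then
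$$
 I-I_{\Phi_k}-W_k\,\th\wedge(d\th)^{n-1}-d\widetilde\eta_k
$$
has order $\ge k+1$, and it satisfies the hypothesis by \S\ref{normal}. This completes the induction.
\qed

\section{Proof of Proposition \ref{propDiv}}\label{sec-div}

We follow \S\ref{proof1} and show that the term $C$ in \eqref{flat1} can be omitted at each step. Only divergences are then subtracted, so the hypothesis is preserved. For $k=0$ there is no such term.

Let $k\ge1$. Since $\int_{M_t}I$ is constant, the integral in \eqref{hyp} is zero. By \eqref{flat1}, $\int_SC(f_1,\dots,f_k)=0$ for all $f_i$. Lemma \ref{free} then shows that the class of $C$ lies in the kernel of
$$
 h^{2n-1}(Y,\calK)\to h^{2n-1}(Y,\calV^{\otimes k}\boxtimes\conj\calV{}^{\otimes k}).
$$

This map is injective. Indeed, its kernel is built from subquotients of the groups $h^{2n-1-m}$ of the terms of degree $m\ge1$ in the resolution of $\calK$. For the free and the one-sided summands these groups vanish, as we saw in the proof of Proposition \ref{key} (i). For the last term the group is $H^{2n-1-2k}(Y)\otimes E$, which vanishes because the degree is odd.

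Hence the class of $C$ is zero, and so is its image in $h^{2n-1}(Y,\calK\otimes\calB)$. We can therefore absorb $C$ into $d\eta_k$.
\qed

\begin{rem}\rm
The difference between Theorems \ref{thmAll} and \ref{thmPE} comes from the topology of $J$. Up to homotopy, the jets of all contact forms make a circle bundle over $Y$, and this creates no new class of degree $2n-1$. A pseudo-Einstein scale factors as $s\conj s$, which gives a bundle of $2$-tori. The second circle produces the classes $\gamma_\phi$, and with them the total $Q'$-curvature and Marugame's invariants.
\end{rem}

\end{document}
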